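# Computational Optimality of Convex Formulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nonconvex misfits are used in inverse problems in the hope that they tolerate more outliers than convex ones. Suppose that a $k$-sparse signal is measured by a Gaussian matrix, that the errors are independent of the matrix, and that only a fraction $\alpha$ of them are small. Up to logarithmic factors, the global minimizer of a nonconvex misfit recovers the signal from $k/\alpha$ measurements, while the Huber misfit uses $k/\alpha^2$. This paper shows that every stable polynomial-time algorithm needs $k^{1-o(1)}/\alpha^2$ measurements, assuming the quantum hardness of standard worst-case lattice problems. Under a subexponential assumption, the bound is tight up to a polylogarithmic factor. The best earlier bound was of order $\sqrt k/\alpha^2$ and applied to statistical query algorithms. The result follows from a general theorem, which identifies the least error attainable in polynomial time for a class of inverse problems with integer unknowns. The same theorem shows that basis pursuit near full sampling, and box-constrained least squares for large alphabets, are optimal in the same sense.

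## 1. Introduction

Many inverse problems are posed as

$$
\underset{x}{\text{minimize}}\quad \rho(b-Ax)\quad\text{subject to}\quad \phi(x)\le\tau, \tag*{$\mathcal P(b,\tau)$}
$$

where $\rho$ measures misfit and $\phi$ is a regularizer. Aravkin, Burke, and Friedlander [2] characterize the subdifferential of the value function when both are convex. A motivating application is sparse recovery in the presence of outliers. In their experiment the outliers are independent of a Gaussian matrix $A$, and the nonconvex Student's t misfit often improves on the Huber misfit. They point out that their method carries no guarantee in the nonconvex case.

This raises a basic question. How much can be gained by giving up convexity, if the computation must remain tractable? We answer it, up to lower-order factors, for all polynomial-time algorithms at once. Global nonconvex minimization can save a factor of about $1/\alpha$ in the number of measurements, where $\alpha$ is the fraction of accurate data. Under standard assumptions about lattices, essentially none of this saving is available in polynomial time.

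### 1.1. Examples

Let $b=Ax+\zeta$, where $A\in\mathbb R^{m\times n}$ is Gaussian and $x$ is $k$-sparse. Let each $\zeta_i$ be a Gaussian-shaped random integer of typical size $1/\alpha$, plus a tiny perturbation. About $\alpha m$ of these integers vanish, and exhaustive search finds the corresponding equations once $\alpha m$ is somewhat larger than $k$. We show that, for a suitable random $x$ and for $m$ up to nearly $k/\alpha^2$, no efficient algorithm can tell these errors from ordinary Gaussian noise.

The table lists this result and two companions. It suppresses polylogarithmic factors under hypothesis (S) of section 2, and arbitrarily small powers of the dimension under the weaker hypothesis (P).

| Problem | Exhaustive search succeeds | Convex formulation succeeds | Efficient recovery requires |
|---|---|---|---|
| Regression with a fraction $\alpha$ of inliers | $m\gtrsim k/\alpha$ | $m\gtrsim k/\alpha^2$ | $m\gtrsim k/\alpha^2$ |
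| $k$-sparse vector in $\mathbb R^N$ from $M$ measurements | $N-M\lesssim N-k$ | $N-M\lesssim (N-k)^2/N$ | $N-M\lesssim (N-k)^2/N$ |
| Vector in $\{1,\dots,L\}^N$ from a noisy square system | $\mathrm{SNR}\gtrsim L^2$ | $\mathrm{SNR}\gtrsim L^3$ | $\mathrm{SNR}\gtrsim L^3$ |

The last column is the contribution of this paper.

### 1.2. Formulations

Errors that are independent of $A$ are called *oblivious*. Wright and Ma [28] showed that convex programs can correct such errors even when they affect most of the data. Quantitative results for the Huber misfit, the 1-norm, and thresholding methods followed [26, 23, 11, 10], and reach a sample size of order $n/\alpha^2$ for dense signals. The sparse case is treated in [9]. Errors that may depend on $A$ lead to different phenomena [17, 7].

Exhaustive search needs only about $n/\alpha$ measurements. Diakonikolas, Gao, Kane, Lafferty, and Pensia [6] gave evidence for a computational gap by proving a lower bound of order $\sqrt n/\alpha^2$, up to logarithms, for statistical query algorithms. That bound is a factor $\sqrt n$ below the convex one, and it exceeds $n/\alpha$ only when $\alpha<n^{-1/2}$. Theorem 4.2 recovers the missing factor and removes the restriction on the algorithm. The use of discrete Gaussian errors comes from [6].

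Worst-case lattice problems were connected to Gaussian estimation by Bruna, Regev, Song, and Tang [4], and further by Gupte, Vafa, and Vaikuntanathan [14]. Applications include periodic neurons [22], sparse regression [15], and perceptrons and number partitioning [27]. The difficulty here is that our observations are not reduced modulo one. They carry linear information about the signal, which eventually makes the problem easy. A tight reduction has to reproduce this information without knowing the signal.

Our results have two limitations besides the hardness assumption. First, they do not determine constant factors, so they say nothing about a fixed outlier fraction such as the one in [2]. Second, the accurate measurements carry noise of size $k^{-C}$, where $C$ is arbitrary, whereas in [6] they are exact. Some noise is needed in our construction, because lattice basis reduction can exploit exact integer structure; compare [22].

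### 1.3. Approach

We compare a linear model with integer unknowns to the same model with Gaussian unknowns. The likelihood ratio between them depends on the data only through the *fractional part* of the Tikhonov estimate. We therefore generate the data backwards. We start from the fractional part, lift it to a full Tikhonov estimate, and then draw data consistent with that estimate. The required fractional part is a Gaussian vector modulo one. It can be built from a lattice instance of very small dimension, hidden by a random rotation.

Section 2 collects the tools. Section 3 gives the general theorem, section 4 applies it to robust misfits, and section 5 treats two further formulations. All proofs are in the appendix (section 6).

### 1.4. Notation

We write $\|\cdot\|$ for the Euclidean and operator norms. A *standard Gaussian* vector or matrix has independent $\mathcal N(0,1)$ entries. The density of $\mathcal N(0,V)$ is $g_V$. The law on $\mathbb Z^N$ with masses proportional to $g_D(e-c)$ is $\mathcal N_{\mathbb Z}(c,D)$. The $r$th smallest singular value of $H$, zeros included, is

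$$
s_r(H):=\min_{\dim E=r}\ \max_{v\in E,\ \|v\|=1}\|Hv\|.
$$

For a standard Gaussian $G\in\mathbb R^{N\times r}$ and a fixed matrix $B$, each of the inequalities

$$
\|BG\|\le\|B\|_F+(\sqrt r+t)\|B\|,\qquad s_1(G)\ge\sqrt N-\sqrt r-t \tag{1.1}
$$

fails with probability at most $e^{-t^2/2}$. These are standard consequences of Gaussian comparison and concentration [13, 19].

A quantity is *negligible* if it is $O(N^{-c})$ for every $c$. A probability is *overwhelming* if its complement is negligible. An *efficient* algorithm is randomized, possibly nonuniform, and runs in polynomial time. Real numbers are handled to polynomially many bits, and we suppress the negligible rounding errors. Two sequences of laws are *indistinguishable* if the acceptance probabilities of every efficient test differ negligibly.

## 2. Lattices and Gaussians

### 2.1. Hardness assumptions

The *learning with errors* problem $\mathrm{LWE}(\ell,q)$ asks to tell independent samples

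$$
(u,\ \langle u,z\rangle+\varepsilon \bmod q),\qquad u\ \text{uniform in }\mathbb Z_q^\ell,
$$

from uniform samples in $\mathbb Z_q^{\ell+1}$, with success probability at least $3/4$ in each case. The errors $\varepsilon$ and the entries of the common secret $z$ are independent $\mathcal N(0,\ell)$ variables, rounded to integers. Call the problem *$T$-hard* if no algorithm with running time $T(\ell)$ solves it for infinitely many $\ell$ with a prime $q\in[\ell,T(\ell)]$. We use either of two standard hypotheses.

**(P)** LWE is $\ell^C$-hard for every constant $C$.

**(S)** LWE is $2^{\ell^{\epsilon_0}}$-hard for some $\epsilon_0\in(0,1/2]$.

By Regev [21], together with the reduction to short secrets in [1], a failure of (P) gives polynomial-size quantum circuits that approximate the length of a shortest vector in *every* lattice of the corresponding dimension to within a polynomial factor. Hypothesis (S) is the usual subexponential strengthening.

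A sequence $\Gamma=\Gamma(N)$ is *admissible* if either

- (P) holds and $\Gamma=\Omega(N^\epsilon)$ for some $\epsilon>0$, or
- (S) holds and $\Gamma=\Omega((\log N)^{8/\epsilon_0})$.

All of our lower bounds are tight up to a fixed power of $\Gamma$.

### 2.2. Gaussians modulo one

The first lemma is the sampler analyzed in [12], specialized to the integer lattice.

**Lemma 2.1 (Lifting).** *Let $d$, $\|c\|$ and $\|V\|$ be polynomially bounded in $N$, and let $V\succeq(\log N)^2I_d$. There is an efficient map $\mathrm{Lift}_{c,V}$ that sends $t\in\mathbb R^d/\mathbb Z^d$ to a random point of $t+\mathbb Z^d$, and chooses $\mu$ with probability $g_V(\mu-c)$, up to a uniformly negligible relative error. In particular, $\sum_{\mu\in t+\mathbb Z^d}g_V(\mu-c)$ differs negligibly from $1$.*

The second lemma is a form of the hardness of continuous LWE [4, 14]. We include a proof, along the lines of [14], because we need a secret that is Gaussian in a space of arbitrarily large dimension.

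**Lemma 2.2 (Pseudorandom fractional parts).** *Let $\Gamma$ be admissible, $\Gamma\le r\le N$, and $\theta^2=\Gamma/(54r)$. Let $\beta\in(0,1]$ with $1/\beta$ polynomially bounded. Let $G\in\mathbb R^{N\times r}$, $s\in\mathbb R^r$ and $w\in\mathbb R^N$ be independent and standard Gaussian. Then*

$$
(G,\ \theta Gs+\beta w \bmod 1)
$$

*is indistinguishable from $(G,t)$, where $t$ is uniform on $\mathbb R^N/\mathbb Z^N$ and independent of $G$.*

## 3. An indistinguishability theorem for inverse problems

Fix $H_0\in\mathbb R^{M\times N}$, $c\in\mathbb R^N$ and $D=\operatorname{diag}(\sigma_1^2,\dots,\sigma_N^2)$, where $M$, $\|H_0\|$, $\|c\|$ and $\|D\|$ are polynomially bounded. Let $O$ be a uniformly random orthogonal matrix, set $H=H_0O$, and consider the observations

$$
y=He+w,\qquad y'=e+D^{1/2}w'.
$$

Here $w$ and $w'$ are standard Gaussian, and $O,e,w,w'$ are independent. In the *integer model*, $e\sim\mathcal N_{\mathbb Z}(c,D)$. In the *Gaussian model*, $e\sim\mathcal N(c,D)$. The auxiliary observation $y'$ is used to validate estimators.

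**Theorem 3.1 (Integer and Gaussian unknowns).** *Let $\Gamma$ be admissible. Suppose that $\min_i\sigma_i^2\ge\Gamma$ and that, for some integer $r\in[\Gamma,N]$,*

$$
s_r(H_0)^2+\frac1N\sum_{i=1}^N\sigma_i^{-2}\ \le\ \frac{r}{N\Gamma}. \tag{3.1}
$$

*Then the laws of $(O,y,y')$ in the two models are indistinguishable.*

The covariance splitting in the proof is related to Peikert's convolution sampler [20] and to the simulation of Gaussian hints in cryptography [3, 18].

In the Gaussian model, the best estimate of $e$ from $(H,y)$ is the Tikhonov solution

$$
\operatorname*{arg\,min}_{v\in\mathbb R^N}\ \|y-Hv\|^2+\|D^{-1/2}(v-c)\|^2 .
$$

Its error covariance is $\Sigma_0:=(D^{-1}+H^TH)^{-1}$. In the integer model the data may determine $e$ exactly, but efficient estimators cannot profit from this.

**Corollary 3.2 (Least error in polynomial time).** *Under the hypotheses of Theorem 3.1, every efficient estimator $\hat e(H,y)$ satisfies the following in the integer model.*

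1. *$\mathbb E\|\hat e-e\|^2\ge\mathbb E\operatorname{tr}\Sigma_0$, up to a negligible term. The Tikhonov solution attains this value up to a negligible term.*
2. *$\|\hat e-e\|^2\ge N\Gamma/100$ with overwhelming probability.*

By conditioning, Theorem 3.1 and Part 2 also hold for random $(H_0,c,D)$ that are independent of $O$, are revealed to the algorithm, and satisfy the hypotheses with overwhelming probability. This covers Gaussian matrices $H$, whose law is invariant under rotation.

Condition (3.1) is nearly the weakest possible. Take $D=\sigma^2I$ with $\Gamma\le\sigma^2\le N$. If (3.1) fails for every $r\ge\Gamma$, then

$$
\frac1N\operatorname{tr}\Sigma_0=\frac1N\sum_{r=1}^N\frac1{\sigma^{-2}+s_r(H_0)^2}\le\Gamma(1+\log N).
$$

Thus Tikhonov regularization is optimal among efficient methods whenever its mean squared error per entry exceeds $\Gamma(1+\log N)$. When that error is $o(1)$, rounding already recovers almost every entry.

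## 4. Robust misfits

Let $A\in\mathbb R^{m\times n}$ be standard Gaussian, with rows $a_i$, and consider

$$
b=Ax+\zeta,\qquad \|x\|_0\le k,\qquad \#\{i:|\zeta_i|\le\delta\}\ge\alpha m, \tag{4.1}
$$

where $\delta>0$ and $(x,\zeta)$ is independent of $A$. Let $\rho_\kappa$ be the Huber function, scaled to be 1-Lipschitz. It equals $u^2/(2\kappa)$ for $|u|\le\kappa$ and $|u|-\kappa/2$ otherwise, and $\rho_0(u)=|u|$.

We first record what convex and nonconvex formulations achieve. Bounds of this kind are known [11, 10, 9, 6], and we prove this version for completeness.

**Theorem 4.1 (Convex and nonconvex recovery).** *There is an absolute constant $C_1$ such that, for each fixed $(x,\zeta)$ satisfying (4.1), each of the following holds with probability at least $0.99$.*

1. *Let $\rho(v)=\sum_i\rho_\kappa(v_i)$ with $0\le\kappa\le\delta$, and let $\phi=\|\cdot\|_1$. If $m\ge C_1k\log(2n/k)/\alpha^2$, then every solution $\hat x$ of $\mathcal P(b,\|x\|_1)$ satisfies $\|\hat x-x\|\le5\delta$. When $k=n$, the constraint may be dropped.*
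2. *Let $\rho(v)=\#\{i:|v_i|>\delta\}$ and $\phi=\|\cdot\|_0$. If $m\ge C_1k\log(2n/(\alpha k))/\alpha$, then every solution $\hat x$ of $\mathcal P(b,k)$ satisfies $\|\hat x-x\|\le8\delta/\alpha$.*

Our main result says that between these two sample sizes an efficient algorithm cannot even find a vector correlated with the signal.

**Theorem 4.2 (Optimality of the Huber formulation).** *Fix $C\ge1$ and $\epsilon\in(0,1)$. Either assume (P) and set $\Lambda=k^\epsilon$, or assume (S) and set $\Lambda=(\log k)^{16/\epsilon_0}$. Let $k\to\infty$ with $k\le n\le k^C$, $m\le k^C$, $\delta=k^{-C}$, and*

$$
\frac{4k}{\alpha}\ \le\ m\ \le\ \frac{k}{\Lambda\,\alpha^2}. \tag{4.2}
$$

*Then there is a random pair $(x,\zeta)$, independent of $A$ and with independent, identically distributed, symmetric errors $\zeta_i$, that has the following properties.*

1. *With overwhelming probability, (4.1) holds and $\|x\|\ge1$.*
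2. *For every efficient nonzero estimator $\hat x(A,b)$,*
$$
\frac{\langle\hat x,x\rangle}{\|\hat x\|\,\|x\|}\to0\quad\text{in probability}.
$$
*In particular, $\|\hat x-x\|\ge(1-o(1))\|x\|$ with probability tending to one.*

The estimator may know the support of $x$ and the law of $(x,\zeta)$. The conclusion applies to every efficient procedure built on the Student's t misfit or on any other, whatever its initialization and its rule for choosing $\tau$.

Because $C$ is arbitrary, the theorem excludes every error bound of the form $\mathrm{poly}(n,m)\,\delta$. It also covers algorithms designed for exact inliers that read $O(\log k)$ bits of each $b_i$, since for large $C$ the perturbation is unlikely to change any of those bits.

## 5. Applications

We now apply Corollary 3.2 to two other convex formulations. Throughout this section, $\Gamma$ is admissible and $w$ is an independent standard Gaussian vector.

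### 5.1. Basis pursuit

A fixed $k$-sparse vector $e\in\mathbb R^N$ is determined almost surely by $k+1$ exact Gaussian measurements. Basis pursuit, which minimizes $\|v\|_1$ subject to $Fv=Fe$, needs the larger number given by the Donoho–Tanner curve [8]. The next result shows that the quadratic shape of this curve near full sampling is forced by computation. Part 1 is classical.

**Corollary 5.1.** *Let $F\in\mathbb R^{M\times N}$ be standard Gaussian, with $M<N$, and let $k\le N-\sqrt N$.*

1. *If $N-M\le(N-k)^2/(C_1N)$, then basis pursuit recovers each fixed $k$-sparse vector with probability at least $0.99$.*
2. *If $N-M\ge36\,\Gamma(N-k)^2/N$, then there is a random $e\in\mathbb Z^N$, independent of $F$, with the following property. For every $C$ and every efficient estimator $\hat e(F,\,Fe+N^{-C}w)$, with overwhelming probability $e$ is $k$-sparse, $\|e\|_\infty\le N$, and $\|\hat e-e\|^2\ge N$.*

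### 5.2. Box-constrained least squares

Let $A\in\mathbb R^{N\times N}$ be standard Gaussian, let $e$ be uniform on $\{1,\dots,L\}^N$, and let

$$
b=Ae+\eta\sqrt N\,w .
$$

This is the standard real model of multi-antenna detection. Its signal-to-noise ratio is of order $L^2/\eta^2$. The *box relaxation* minimizes $\|b-Av\|$ over $[1,L]^N$. After a translation it is $\mathcal P(b,\tau)$ with $\phi=\|\cdot\|_\infty$. Its error rate for fixed $L$ is computed in [25], and the exponential cost of sphere decoding is established in [16]. The next theorem gives a lower bound for all efficient detectors.

**Theorem 5.2 (Optimality of the box relaxation).** *Let $\Gamma^2\le L\le N/\Gamma$. Each of the following holds with probability tending to one.*

1. *If $\eta\le1/\log N$, then $e$ is the unique minimizer of $\|b-Av\|$ over $\{1,\dots,L\}^N$.*
2. *If $\eta\le1/(\sqrt L\log N)$, then the solution $\hat e$ of the box relaxation satisfies $\|\hat e-e\|^2=o(N)$.*
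3. *If $\eta\ge\Gamma/\sqrt L$, then any given efficient estimator $\hat e(A,b)$ satisfies $\|\hat e-e\|^2\ge N$.*

## 6. Appendix: Proofs of results

We use one elementary fact repeatedly.

**(M)** If an efficiently computable statistic $T$ has polynomially bounded second moments under two indistinguishable laws, then its two means differ negligibly.

To see this, clip $T$ to $[-B,B]$. Each mean changes by at most $\mathbb ET^2/B$. For polynomial $B$, the clipped statistic, rescaled to $[0,1]$, is the acceptance probability of an efficient test. Since $B$ may be any polynomial, (M) follows.

### Proof of Lemma 2.1

For $v\ge(\log N)^2$, Poisson summation gives

$$
\sum_{j\in\mathbb Z}g_v(t+j)=\sum_{j\in\mathbb Z}e^{-2\pi^2vj^2}e^{2\pi\mathrm i jt}=1+O\big(e^{-2\pi^2(\log N)^2}\big), \tag{6.1}
$$

uniformly in $t$. Factor $g_V(\mu-c)$ into the conditional densities of $\mu_i$ given $\mu_1,\dots,\mu_{i-1}$. Each is Gaussian, with variance between the extreme eigenvalues of $V$. For $i=1,\dots,d$, draw $\mu_i\in t_i+\mathbb Z$ with probability proportional to its conditional density. The probability of $\mu$ is then $g_V(\mu-c)$ divided by $d$ normalizing constants of the form (6.1). Each draw can be carried out to negligible error by enumerating polynomially many points. ∎

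### Proof of Lemma 2.2

Suppose that an efficient test has advantage at least $N^{-c}$ for infinitely many $N$. Set $\ell=\lfloor\Gamma^{1/4}\rfloor$, so that $\ell=\Omega((\log N)^4)$. Choose a polynomially bounded prime $q\ge N^{c+3}/\beta$. We solve $\mathrm{LWE}(\ell,q)$ in time polynomial in $N$. This time and $q$ are both polynomial in $\ell$ in the first case of admissibility, and at most $2^{\ell^{\epsilon_0}}$ in the second, which gives a contradiction.

Take $N$ samples, written as $(U,v)\in\mathbb Z_q^{N\times\ell}\times\mathbb Z_q^N$, and a guess $\nu\in\{1,\dots,4\ell^2\}$ for $\|z\|^2$. Proceed as follows.

1. Draw $R$ as the norm of an $\mathcal N(0,\theta^2I_r)$ vector, and set $a=R/\sqrt\nu$. With overwhelming probability $R\ge\theta\sqrt r/2$, and then $a\ge\sqrt\Gamma/(30\ell)\ge\log N$.
2. Let $J$ have independent uniform entries in $[0,1)$. Apply $\mathrm{Lift}_{0,a^2}$ to each entry of $(U+J)/q$, and call the result $X$.
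3. Draw a standard Gaussian $X'\in\mathbb R^{N\times(r-\ell)}$ and a uniform orthogonal $Q\in\mathbb R^{r\times r}$. Output
$$
G=[\,X/a\ \ X'\,]\,Q^T,\qquad t=v/q+\beta w \bmod 1 .
$$

The entries of $(U+J)/q$ are independent and uniform modulo one. By Lemma 2.1, conditionally on $(R,Q,z)$, the law of $G$ is therefore negligibly close to standard Gaussian. We also use the fact that shifting $\beta w$ by a vector $h$ changes its law by at most $\|h\|/\beta$ in total variation.

Suppose that the samples are uniform. Adding to $v/q$ an independent uniform vector in $[0,1/q)^N$ would make $t$ exactly uniform and independent of $G$. Hence, for every $\nu$, the output is within $o(N^{-c})$ of the second law in the lemma.

Suppose instead that $v=Uz+\varepsilon$ modulo $q$. With probability $1-o(1)$ we have $1\le\|z\|^2\le4\ell^2$. Fix such a $z$, and consider the guess $\nu=\|z\|^2$. Define $s$ by

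$$
\theta s=Q\begin{pmatrix}az\\0\end{pmatrix}.
$$

This vector has norm $R$ and an independent uniform direction, so $s$ is standard Gaussian. Because $z$ is an integer vector,

$$
\theta Gs=Xz\equiv\frac vq+\frac{Jz-\varepsilon}{q}\pmod 1 .
$$

With overwhelming probability $\|\varepsilon\|_\infty\le\ell$, and then $\|Jz-\varepsilon\|\le3\sqrt N\ell^{3/2}\le N^2$. The output is thus within $o(N^{-c})$ of the first law in the lemma.

For each $\nu$, use polynomially many fresh batches of samples to estimate the acceptance probability of the test to within $N^{-c}/10$. Estimate its acceptance probability under the second law in the same way. Declare that the samples are not uniform if, for some $\nu$, the two estimates differ by more than $N^{-c}/2$. This succeeds with probability $1-o(1)$. ∎

### Proof of Theorem 3.1

Set

$$
\Sigma:=(2D^{-1}+H^TH)^{-1},\qquad V:=D-\Sigma\succeq D/2\succeq(\log N)^2I .
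$$

Let $f_\Sigma(t):=\sum_{j\in\mathbb Z^N}g_\Sigma(t-j)$ be the density of $\mathcal N(0,\Sigma)$ modulo one. The proof has two parts. In (A) we generate the data from a point of the torus, and in (B) we show that this point is pseudorandom.

**(A)** Fix $O$. In the Gaussian model, let $p$ be the density of $(y,y')$, and let

$$
\mu=\mu(y,y'):=\Sigma\,(D^{-1}c+H^Ty+D^{-1}y').
$$

The posterior law of $e$ is $\mathcal N(\mu,\Sigma)$, and the marginal law of $\mu$ is $\mathcal N(c,V)$. Bayes' rule gives, for every $e\in\mathbb R^N$,

$$
g_D(e-c)\,g_I(y-He)\,g_D(y'-e)=p(y,y')\,g_\Sigma(\mu-e).
$$

Sum this identity over $e\in\mathbb Z^N$. By Lemma 2.1, $\sum_eg_D(e-c)$ differs negligibly from $1$. Up to a negligible relative error, the density of $(y,y')$ in the integer model is therefore

$$
p(y,y')\,f_\Sigma\big(\mu(y,y')\big). \tag{6.2}
$$

Now consider the following efficient map. Given $t\in\mathbb R^N/\mathbb Z^N$, draw $\mu=\mathrm{Lift}_{c,V}(t)$. Then draw $(y,y')$ from its conditional law given $\mu$ in the Gaussian model, which is an explicit Gaussian law.

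If $t$ has density $f$, extended periodically, then by Lemma 2.1 the vector $\mu$ has density $f(\mu)g_V(\mu-c)$. The output therefore has density $p(y,y')f(\mu(y,y'))$. Both statements hold up to negligible error. Thus a uniform $t$ produces the Gaussian model, and by (6.2) a point $t$ with density $f_\Sigma$ produces the integer model.

**(B)** It remains to show that $(O,t)$, where $t$ has conditional density $f_\Sigma$, is indistinguishable from $(O,t)$, where $t$ is independent and uniform.

Take an input $(G,t_0)$ from Lemma 2.2 with $\beta^{-2}=2(2+\|H_0\|^2)$. Let $E$ be an $r$-dimensional subspace on which $H_0$ has norm $s_r(H_0)$. Choose $O$ uniformly among the orthogonal matrices that map the range of $G$ onto $E$. That range is a uniformly random subspace, so $O$ is uniform on the orthogonal group.

By (1.1) with $t=\sqrt r$, and by (3.1), with overwhelming probability

$$
\|HG\|\le3\sqrt N\,s_r(H_0)\le3\sqrt{r/\Gamma},
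$$

$$
\|D^{-1/2}G\|\le\Big(\sum_i\sigma_i^{-2}\Big)^{1/2}+2\sqrt{r/\Gamma}\le3\sqrt{r/\Gamma}.
$$

Hence $\|G^T\Sigma^{-1}G\|\le27r/\Gamma=1/(2\theta^2)$, or equivalently,

$$
\theta^2GG^T\preceq\tfrac12\Sigma . \tag{6.3}
$$

The choice of $\beta$ gives $\beta^2I\preceq\frac12\Sigma$. We may therefore draw a fresh vector

$$
\xi\sim\mathcal N(0,\ \Sigma-\theta^2GG^T-\beta^2I)
$$

and set $t=t_0+\xi$ modulo one. If $t_0=\theta Gs+\beta w$ modulo one, then, conditionally on $(G,O)$, the point $t$ has density $f_\Sigma$. If $t_0$ is independent and uniform, then so is $t$. The result follows from Lemma 2.2. ∎

### Proof of Corollary 3.2

*Part 1.* Clip each $\hat e_i$ to $[c_i-N\sigma_i,\ c_i+N\sigma_i]$. This increases the risk by at most a negligible amount. In both models, $w'$ is independent of $(\hat e,e)$, so

$$
\mathbb E\|\hat e-y'\|^2=\mathbb E\|\hat e-e\|^2+\operatorname{tr}D .
$$

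By Theorem 3.1 and (M), the risks in the two models differ negligibly. In the Gaussian model the risk is at least the Bayes risk $\mathbb E\operatorname{tr}\Sigma_0$. The Tikhonov solution attains the Bayes risk there, and (M) applies to it without clipping.

*Part 2.* Consider first the Gaussian model, and couple $O$ with $G$ as in part (B) above. By (6.3), $\Sigma_0\succeq\Sigma\succeq2\theta^2GG^T$ with overwhelming probability. Given $(G,O,y,\hat e)$, the error $e-\hat e$ is then distributed as $\sqrt2\,\theta Gs$ plus an independent vector, where $s$ is standard Gaussian.

By Anderson's inequality, a centered Gaussian measure gives a centered ball at least as much mass as any of its translates. Moreover, $\|Gs\|^2\ge Nr/2$ with overwhelming probability. Hence, with overwhelming probability,

$$
\|\hat e-e\|^2\ge\theta^2Nr=N\Gamma/54 . \tag{6.4}
$$

To transfer this bound, add observations $y_1=A_1e+w_1$, where $A_1$ is standard Gaussian with $d=\lfloor r/2\rfloor$ rows. Write $A_1=A_1'O$, with $A_1'$ standard Gaussian and independent of $O$. The subspace $E\cap\ker A_1'$ has dimension at least $r/2$. The enlarged system thus satisfies the hypotheses of Theorem 3.1 with $r-d$ and $\Gamma/2$ in place of $r$ and $\Gamma$.

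The estimator does not see the new rows, so in both models

$$
\|y_1-A_1\hat e\|^2=(1+\|\hat e-e\|^2)\,\chi^2_d ,
$$

with an independent chi-squared factor. Consider the test that accepts when this quantity is at most $dN\Gamma/75$. By (6.4), it accepts with negligible probability in the Gaussian model, and hence also in the integer model. But it accepts with overwhelming conditional probability whenever $\|\hat e-e\|^2<N\Gamma/100$. ∎

### Proof of Theorem 4.1

*Part 1.* Define the convex function

$$
\Phi(h):=\frac1m\sum_{i=1}^m\big[\rho_\kappa(\zeta_i+\langle a_i,h\rangle)-\rho_\kappa(\zeta_i)\big],
$$

and the set $T:=\{h:\|h\|=5\delta,\ \|h\|_1\le2\sqrt k\|h\|\}$. By Jensen's inequality, every summand has nonnegative mean. If $h\in T$ and $|\zeta_i|\le\delta$, the mean is at least $5\delta\sqrt{2/\pi}-2\delta-\kappa/2\ge\delta$. Hence $\mathbb E\Phi\ge\alpha\delta$ on $T$.

Symmetrization and the contraction principle [19, Theorem 4.12] give, for a standard Gaussian $a\in\mathbb R^n$,

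$$
\mathbb E\sup_T|\Phi-\mathbb E\Phi|\le\frac4{\sqrt m}\,\mathbb E\sup_{h\in T}|\langle a,h\rangle|=O\Big(\delta\sqrt{\frac{k\log(2n/k)}{m}}\Big).
$$

By Markov's inequality, $\Phi>0$ on $T$ with probability at least $0.99$ if $C_1$ is large.

For a solution $\hat x$, the vector $h=x-\hat x$ satisfies $\Phi(h)\le0$. The constraint gives $\|h\|_1\le2\sqrt k\|h\|$, and this inequality is automatic when $k=n$. If $\|h\|>5\delta$, then convexity and $\Phi(0)=0$ yield a point of $T$ with $\Phi\le0$, a contradiction.

*Part 2.* Let $d=\min(2k,n)$ and $S(h):=\#\{i:|\zeta_i+\langle a_i,h\rangle|\le\delta\}$. It suffices to bound the probability $\pi$ that $S(h)\ge\alpha m$ for some $d$-sparse $h$ with $\|h\|\ge8\delta/\alpha$.

Define $S'$ in the same way from an independent copy of $A$. For each such $h$, the bound on the Gaussian density gives $\mathbb ES'(h)\le\alpha m/10$. Thus $S'(h)\le\alpha m/2$ with probability at least $1/2$, and

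$$
\pi\le2\,\mathbb P\big(\text{some $d$-sparse $h$ has } S+S'\ge\alpha m\text{ and }S-S'\ge\tfrac13(S+S')\big).
$$

Condition on the unordered pairs of corresponding rows of the two matrices, and swap each pair at random. For fixed $h$, Hoeffding's inequality bounds the probability of the event by $e^{-\alpha m/18}$. On each support, the $2m$ indicators are determined by an arrangement of $4m$ hyperplanes in $\mathbb R^d$, so they take at most $(C_2m/d)^d$ joint values, for an absolute constant $C_2$. Therefore, for large $C_1$,

$$
\pi\le2\binom nd(C_2m/d)^d\,e^{-\alpha m/18}\le0.01 .\qquad∎
$$

### Proof of Theorem 4.2

Set

$$
N=m+2,\qquad\Gamma=\sqrt\Lambda,\qquad\sigma=\frac1{6\alpha},\qquad R^2=\frac{32\Gamma}{k},\qquad\delta'=\frac\delta N .
$$

Then $\Gamma$ is admissible and $\Gamma\le k$. By (4.2), $N\ge4k$ and, for large $k$,

$$
\sigma^{-2}\le\frac{36k}{m\Gamma^2}\le\frac{k}{2N\Gamma}. \tag{6.5}
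$$

In particular, $\sigma^2\ge\Gamma$.

Let the first $k$ entries of $x$ be independent $\mathcal N(0,R^2)$ variables, and let the rest be zero. Let $\zeta_i=e_i+\delta'w_i$, with independent $e_i\sim\mathcal N_{\mathbb Z}(0,\sigma^2)$ and $w_i\sim\mathcal N(0,1)$.

*Part 1.* By (6.1), $\mathbb P(e_i=0)=(1+o(1))/(\sigma\sqrt{2\pi})>2\alpha$. Since $\alpha m\ge4k$, at least $\alpha m$ of the $e_i$ vanish with overwhelming probability. Likewise, $\|\delta'w\|_\infty\le\delta$ and $\|x\|^2\ge kR^2/2\ge1$ with overwhelming probability.

*Part 2.* The last $n-k$ columns of $A$ are independent of everything else, and an algorithm can generate them itself. We may therefore take $n=k$. It suffices to show that $\mathbb E\langle u,x\rangle^2=o(kR^2)$ for every efficient $u=u(A,b)$ with $\|u\|\le1$.

Extend the data by two independent measurements to $(\bar A,\bar b)$, with $N$ rows. We claim that the law of $(\bar A,\bar b)$ is indistinguishable from the law obtained when $e\sim\mathcal N(0,\sigma^2I)$. Let $A_0\in\mathbb R^{N\times k}$ be standard Gaussian, and set

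$$
H_0=(R^2A_0A_0^T+\delta'^2I)^{-1/2}.
$$

Then $\|H_0\|\le1/\delta'$. By (1.1), $s_1(A_0)\ge\sqrt N/4$ with overwhelming probability, and so

$$
s_k(H_0)^2\le\frac{16}{R^2N}=\frac{k}{2N\Gamma}.
$$

Together with (6.5), this gives (3.1) with $r=k$, $c=0$ and $D=\sigma^2I$.

From the data $(O,y)$ of Theorem 3.1, form $\bar A=O^TA_0$ and $\bar b=O^TH_0^{-1}y$. The matrix $\bar A$ is standard Gaussian and independent of $e$. Given $(A_0,O,e)$,

$$
\bar b-e\sim\mathcal N(0,\ R^2\bar A\bar A^T+\delta'^2I),
$$

which is the conditional law of $\bar Ax+\delta'w$. This proves the claim.

Compute $u$ from the first $m$ rows, and let

$$
T:=\bar b_{m+1}\langle\bar a_{m+1},u\rangle\cdot\bar b_{m+2}\langle\bar a_{m+2},u\rangle .
$$

Under both laws of $e$ we have $\mathbb ET=\mathbb E\langle u,x\rangle^2$. By (M), it is enough to bound this quantity when $e$ is Gaussian. In that case the posterior covariance of $x$ is at most $R^2I$, and the posterior mean $\bar x$ satisfies

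$$
\mathbb E\|\bar x\|^2=R^4\,\mathbb E\operatorname{tr}\Big[A^T\big(R^2AA^T+(\sigma^2+\delta'^2)I\big)^{-1}A\Big]\le\frac{R^4mk}{\sigma^2}.
$$

Using (6.5), we obtain

$$
\frac{\mathbb E\langle u,x\rangle^2}{kR^2}\le\frac1k+\frac{R^2m}{\sigma^2}\le\frac1k+\frac{1152}{\Gamma}\to0 .\qquad∎
$$

### Proof of Corollary 5.1

Set $\alpha=1-k/N\ge N^{-1/2}$.

*Part 1.* The kernel of $F$ has the same law as the range of a standard Gaussian $A\in\mathbb R^{N\times(N-M)}$. As in [5], basis pursuit succeeds exactly when $h=0$ is the only minimizer of $\|e-Ah\|_1$. Apply the unconstrained case of Part 1 of Theorem 4.1 with $\kappa=0$ and $\zeta=e$, and let $\delta\downarrow0$.

*Part 2.* Take $e\sim\mathcal N_{\mathbb Z}(0,\sigma^2I)$ with $\sigma=1/(6\alpha)$. Let $H=N^CF$ and $r=N-M\ge36\Gamma$. Then $s_r(H)=0$ and

$$
\sigma^{-2}=36\alpha^2\le\frac r{N\Gamma}\le\frac1\Gamma .
$$

Part 2 of Corollary 3.2 gives the error bound. Each entry of $e$ vanishes with probability greater than $2\alpha$, and $\sigma\le\sqrt N$. Hence $e$ is $k$-sparse and $\|e\|_\infty\le N$ with overwhelming probability. ∎

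### Proof of Theorem 5.2

*Part 1.* Let $h\in\mathbb Z^N$ have $\|h\|^2=j\ge1$. The probability that $e+h$ fits the data at least as well as $e$ is at most

$$
\mathbb E\exp\Big(-\frac{\|Ah\|^2}{8N\eta^2}\Big)=\Big(1+\frac{j}{4N\eta^2}\Big)^{-N/2}.
$$

This bound increases with $\eta$, so take $\eta=1/\log N$. Since $\|h\|_1\le j$, there are at most $2^j\binom{N+j}{j}$ such vectors. Consider three ranges of $j$.

- If $j\le\eta^2N$, the count is at most $(4N)^j$ and the probability is at most $\exp(-j/(10\eta^2))$.
- If $\eta^2N<j\le N/200$, the count is at most $\exp(0.04N)$ and the probability is at most $\exp(-0.11N)$.
- If $N/200<j\le NL^2$, a volume comparison bounds the count by $(C_3j/N)^{N/2}$, for an absolute constant $C_3$. Its product with the probability is at most $(4C_3\eta^2)^{N/2}$.

The sum over all $j$ tends to zero.

*Part 2.* All estimates in this part hold with probability tending to one. Let $B=\{i:e_i\in\{1,L\}\}$, let $I$ be its complement, and let $d=|B|\ge N/L\ge\Gamma$. Write $\xi=\eta\sqrt Nw$. Let $h$ minimize $\|\xi-Ah\|$ subject to the box constraints on $e_B+h_B$ only.

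Let $P$ project onto the $d$-dimensional orthogonal complement of the range of $A_I$. Then $h_B$ minimizes $\|P\xi-PA_Bh_B\|$ over a set that contains $0$ and lies in a fixed orthant. Hence

$$
\|PA_Bh_B\|\le2\|P\xi\|\le4\eta\sqrt{Nd}.
$$

The matrix $PA_B$ acts as a $d\times d$ standard Gaussian matrix, and the unit vectors of an orthant have Gaussian width at most $\sqrt{d/2}$. Gordon's inequality [13] therefore gives $\|PA_Bv\|\ge\sqrt d\,\|v\|/5$ on that orthant. It follows that $\|h_B\|\le20\eta\sqrt N$.

The remaining entries are $h_I=A_I^{\dagger}(\xi-A_Bh_B)$. Given $A_I$, the vector $h_B$ depends only on $P\xi$ and $PA_B$, which are independent of the components of $\xi$ and $A_B$ in the range of $A_I$. Conditionally on $(A_I,h_B)$, we thus have

$$
h_I\sim\mathcal N\big(0,\ (N\eta^2+\|h_B\|^2)(A_I^TA_I)^{-1}\big).
$$

Each diagonal entry of $(A_I^TA_I)^{-1}$ is the reciprocal of a $\chi^2_{d+1}$ variable, so all of them are at most $2/d$. Each entry of $h_I$ then has variance $O(\eta^2L)=O((\log N)^{-2})$, and $\|h_I\|_\infty=o(1)$.

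Consequently, $e+h$ satisfies all of the box constraints. Since $A$ is invertible, it is the unique solution of the box relaxation, and $\|h\|^2=o(N)$.

*Part 3.* We write the uniform law as a mixture of discrete Gaussians whose widths shrink near the ends of the interval. Set $K=\log N$ and, for $j\ge0$,

$$
\omega_j=2^j\sqrt\Gamma,\qquad I_j=[K\omega_j,\ L-K\omega_j],
$$

$$
f_j=\mathbf 1_{I_j}*g_{\omega_j^2},\qquad \psi_j=\mathbf 1_{I_j}\cdot\big(1-\mathbf 1_{I_{j+1}}*g_{3\omega_j^2}\big)\ge0 .
$$

Only $O(\log N)$ of the intervals $I_j$ are nonempty. The function $\mathbf 1_{I_{j+1}}*g_{3\omega_j^2}$ has negligible mass outside $I_j$. Hence, up to negligible errors,

$$
\int\psi_j=|I_j|-|I_{j+1}|\le2K\omega_j,\qquad \psi_j*g_{\omega_j^2}=f_j-f_{j+1}.
$$

By (6.1), the second relation holds in $\ell^1(\mathbb Z)$. Moreover, $0\le f_0\le1$, and the sum of $f_0$ over the integers outside $\{1,\dots,L\}$ is negligible. Up to negligible total variation, the uniform law on $\{1,\dots,L\}$ therefore equals

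$$
\frac1L(1-f_0)\mathbf 1_{\{1,\dots,L\}}+\frac1L\sum_j\int\psi_j(c)\,\mathcal N_{\mathbb Z}(c,\omega_j^2)\,dc .
$$

Regard the first term as a mixture of point masses. Up to a negligible error, its weight is $p:=2K\sqrt\Gamma/L$. The assumptions on $L$ give $p=o(1)$ and $pN\ge\Gamma$.

Draw a mixture component independently for each entry of $e$, and reveal the components to the estimator. An entry with a point-mass component is then known. Every other entry is a discrete Gaussian with a known center and a known width $\sigma_i\ge\sqrt\Gamma$. Up to a negligible error, the sum of $\sigma_i^{-2}$ over these entries has mean at most

$$
N\sum_j\frac{2K}{L\omega_j}\le\frac{2pN}{\Gamma}.
$$

By Chernoff's bound, with overwhelming probability at most $2pN$ entries are known and $\sum_i\sigma_i^{-2}\le3pN/\Gamma$.

Subtract the contribution of the known entries from $b$. What remains is an integer model with $N'\ge N/2$ unknowns and matrix $H=A'/(\eta\sqrt N)$, where $A'$ consists of the remaining columns. Let $r=\lceil6pN\rceil$.

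Szarek [24] proves that, for $d\le N/2$, the bound $s_d(A)=O(d/\sqrt N)$ holds with probability $1-O(\exp(-\Omega(d^2)))$. By interlacing, $s_r(A')\le s_{r+N-N'}(A)=O(p\sqrt N)$ with overwhelming probability. Since $\eta^2\ge\Gamma^2/L$ and $K=o(\sqrt\Gamma)$,

$$
s_r(H)^2=O\Big(\frac{p^2L}{\Gamma^2}\Big)=o\Big(\frac p\Gamma\Big),\qquad \frac1{N'}\sum_i\sigma_i^{-2}\le\frac{r}{2N'\Gamma}.
$$

Thus (3.1) holds in dimension $N'$. Part 2 of Corollary 3.2 gives $\|\hat e-e\|^2\ge N'\Gamma/100\ge N$. ∎
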